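\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\IC}{IC}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
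\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Ta}{{\hat{T}_a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[A criterion for the Deligne-Langlands correspondence]{A sharp criterion for the Deligne-Langlands correspondence with unequal parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly when the Deligne-Langlands correspondence holds in Antor's geometric model of affine Hecke algebras with unequal parameters. It holds at a central character if and only if the simple modules with that central character have finite projective dimension. It holds at all central characters if and only if the parahoric subalgebras are semisimple. This removes the geometric hypotheses and the simple connectedness from Antor's classification theorem, and replaces his torsion-freeness hypothesis by a necessary and sufficient condition. We make the condition explicit in every type, including $F_4$ and $G_2$. The proof is uniform and uses no classification of orbits. As a by-product, it shows that the nilcone of any rooted representation has finitely many orbits and carries a Springer correspondence, in every characteristic.
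\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kazhdan and Lusztig \cite{KL87} classified the simple modules of an affine Hecke algebra with one parameter $q$, not a root of unity, in terms of nilpotent orbits and local systems (see also \cite{CG97}). Reeder \cite{Re02} extended their theorem to groups that are not simply connected. Roots of unity were considered by Grojnowski \cite{Gr94} and by Xi \cite{Xi94,Xi07}, who proved that the classification persists exactly when the Poincar\'e polynomial of the Weyl group does not vanish at $q$.

Less is known for unequal parameters. Lusztig's cuspidal local systems \cite{Lu95a} reach certain one-parameter families, and Solleveld \cite{So12} treats positive parameters by harmonic analysis. For classical types, Kato \cite{Ka09} proved an exotic Deligne-Langlands correspondence under explicit sufficient conditions on the parameters. Antor \cite{An25a} then found a geometric model which includes the exceptional types. The purpose of this paper is to find the exact range in which this model yields a Deligne-Langlands correspondence.

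We recall his construction. Let $G$ be a connected reductive group over an algebraically closed field $k$, with maximal torus $T$, root system $\Phi$ and Weyl group $W$. Let $B\supset T$ be the Borel subgroup with roots $\Phi^-$. An \emph{$I$-rooted representation} is a $G$-module $V=\bigoplus_{i\in I}V_i$ whose non-zero weights are the roots, each with multiplicity one. The adjoint representation is an example with $|I|=1$. The main example with $|I|=2$ is $\mathfrak{g}_s\oplus\mathfrak{g}/\mathfrak{g}_s$, where $\mathfrak{g}_s$ is the short root submodule. It exists in characteristic $2$ for $B_n$, $C_n$, $F_4$ and in characteristic $3$ for $G_2$. Put $V^-:=\bigoplus_{\alpha\in\Phi^-}V_\alpha$ and consider
\[
\mu:\tilde V:=G\times^BV^-\rightarrow V,\qquad \fN(V):=\mu(\tilde V),\qquad \cB_x:=\mu^{-1}(x).
\]
The $i$-th factor of $\Gm^I$ acts on $V_i$ with weight $-1$, and $\mu$ is $G\times\Gm^I$-equivariant.

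For $t\in(\CC^\times)^I$ write $t_\alpha:=t_i$ if $V_\alpha\subset V_i$, and let $\cH_t$ be the complex affine Hecke algebra with parameters $t_\alpha$. Its central characters $\chi_a$ are given by pairs $a=(s,t)$ with $s\in\cT:=\CC^\times\otimes X_*(T)$. Let $\Ta\subset\hat T:=T\times\Gm^I$ be the subgroup scheme cut out by the characters that are trivial on $a$. For $x\in\fN(V)^{\Ta}$ let $A(a,x)$ be the component group of the stabilizer of $x$ in $G^{\Ta}$, and put
\begin{align*}
\Sigma(a,x)&:=\{\rho\in\Irr(A(a,x))\mid \rho\text{ occurs in }H_*(\cB_x^{\Ta})\},\\
\cP(G,V,a)&:=\{(x,\rho)\mid x\in\fN(V)^{\Ta},\ \rho\in\Sigma(a,x)\}/G^{\Ta}.
\end{align*}
We write $\Irr(\cH_{\chi_a})$ for the set of simple $\cH_t$-modules with central character $\chi_a$. The Deligne-Langlands correspondence at $a$ is a bijection
\begin{equation}\label{eq:DL}\tag{DL}
\Irr(\cH_{\chi_a})\overset{1:1}{\longleftrightarrow}\cP(G,V,a).
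\end{equation}

Antor proves \eqref{eq:DL} under three hypotheses \cite[Theorem 4.26]{An25a}: the derived subgroup of $G$ is simply connected, the group $\langle t_i\mid i\in I\rangle$ is torsion-free, and a certain fixed point subrepresentation of $V$ satisfies conditions (A1)-(A3). These conditions ask for finitely many nilpotent orbits, a Springer correspondence, and the vanishing of odd homology for Springer fibers. He verified them by explicit computation for $G_2$, and later for $F_4$ at positive real central characters \cite{An25b}. He also asked for the exact set of parameters for which \eqref{eq:DL} holds \cite[Remark 5.8]{An25a}.

Our main theorem needs none of these hypotheses. By a \emph{parahoric subalgebra} of $\cH_t$ we mean the Hecke algebra of a finite standard parabolic subgroup of the affine Weyl group.

\begin{mainthm}[Theorem \ref{thm:criterion}]\label{thm:A}
Let $G$ be any connected reductive group, $V$ any $I$-rooted representation and $a=(s,t)$ arbitrary. The following are equivalent:
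\begin{enumerate}[label=(\roman*)]
\item There is a bijection \eqref{eq:DL}.
\item Every module in $\Irr(\cH_{\chi_a})$ is projective over every parahoric subalgebra.
\item Every module in $\Irr(\cH_{\chi_a})$ has finite projective dimension over $\cH_t$.
\end{enumerate}
If they hold, then $G^{\Ta}$ has finitely many orbits on $\fN(V)^{\Ta}$, and the decomposition theorem provides a canonical bijection \eqref{eq:DL}.
\end{mainthm}

Call $t$ \emph{regular} if all parahoric subalgebras of $\cH_t$ are semisimple. The next result answers Antor's question.

\begin{mainthm}[Theorem \ref{thm:global}, Proposition \ref{prop:table}]\label{thm:B}
The correspondence \eqref{eq:DL} holds at $(s,t)$ for all $s\in\cT$ if and only if $t$ is regular. This is the case whenever $\langle t_i\mid i\in I\rangle$ is torsion-free. If $\Phi$ is irreducible, with parameter $t_1$ on short roots and $t_2$ on long roots, then $t$ fails to be regular exactly when one of the conditions in its row of the following table holds.
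\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l}
B_n& 2\le\ord(t_2)\le n;\quad t_1=-t_2^{j}\text{ for some }|j|<n\\ \hline
C_n& 2\le\ord(t_1)\le n;\quad t_1^j=-1\text{ or }t_2=-t_1^{j}\text{ for some }|j|<n\\ \hline
F_4& \ord(t_1)\in\{2,3,4,6\};\quad \ord(t_2)\in\{2,3,6\};\\
& \ord(t_1t_2^{\pm1})\in\{2,4,6\};\quad -1\in\{t_1^2t_2^{\pm1},\,t_1^3t_2^{\pm1},\,t_1t_2^{\pm2}\}\\ \hline
G_2& \ord(t_1)\in\{2,3\};\quad t_2=-1;\quad \ord(t_1t_2^{\pm1})=3
\end{array}
\]
Here $\ord$ denotes the multiplicative order.
\end{mainthm}

For $k=\CC$ and $V=\mathfrak g$ we recover the classifications of Kazhdan-Lusztig, Reeder and Xi. For the exotic representation of $G_2$ we show in addition that no local systems appear for any regular $t$ (Corollary \ref{cor:G2}). The parameter $t=1$ is regular by Maschke's theorem, and this case gives two of the three conditions which Antor expected to hold for all rooted representations.

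\begin{mainthm}[Corollary \ref{cor:springer}]\label{thm:C}
Conditions (A1) and (A2) hold for every rooted representation. That is, $G$ has finitely many orbits on $\fN(V)$, and $\Irr(W)$ is in bijection with $\cP(G,V,(1,1))$.
\end{mainthm}

In particular, we obtain a uniform proof that $\mathfrak g$ has finitely many nilpotent orbits. In bad characteristic, the earlier proofs known to us go case by case and end with the computations of \cite{HS85}. We neither use nor prove (A3). As in \cite{An25a}, we do not consider the third parameter allowed in \cite{Ka09}.

The proof runs as follows. Let $\bS$ be the Springer sheaf on $\fN(V)^{\Ta}$. Its \emph{equivariant} Ext-algebra has the same completion as $\cH_t$. If that algebra has finite global dimension, then every equivariant complex is an extension of an object right orthogonal to $\bS$ by an object built from $\bS$. Braden's theorem \cite{Br03} shows that the left and right orthogonals of $\bS$ agree, so the extension splits. Now the extension by zero of an irreducible local system on an orbit is indecomposable. It is therefore either built from $\bS$ or orthogonal to it, and both \eqref{eq:DL} and the finiteness of orbits follow. For the converse we show that \eqref{eq:DL} makes $\bS$ a strong generator of the category it generates, and then use formality.

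This reverses the usual order of argument. Orthogonal decompositions in Springer theory are normally deduced from the theory of cuspidal local systems \cite{Lu95b,RR16}, and Kato \cite{Ka17} deduces finite global dimension of Ext-algebras from hypotheses that include finiteness of orbits. On the algebraic side, the link between global dimension and parahoric subalgebras appears in \cite{OpS09,OlS14}.

Section \ref{sec:ext} compares $\cH_t$ with the Ext-algebra and collects the homological algebra. Section \ref{sec:block} proves \eqref{eq:DL} under the assumption of finite global dimension. Section \ref{sec:criterion} proves the converse and assembles the main theorems. Section \ref{sec:regular} computes the regular parameters and treats $G_2$ and $F_4$. Appendix \ref{sec:app} contains three lemmas on triangulated categories.

\section{The equivariant Ext-algebra}\label{sec:ext}

We keep the notation of the introduction and fix $a=(s,t)$. Put $X^*:=X^*(T)$ and $\cB:=G/B$. Let $w_0\in W$ be the longest element and $W_s\subset W$ the stabilizer of $s$. Fixed loci and stabilizers carry their reduced structure, although $\Ta$ itself may be non-reduced. Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\CC$, and $H_*$ is Borel-Moore homology. We use the standard properties of equivariant derived categories \cite{BL94} freely.

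\subsection{Fixed points}
Let $Z:=\tilde V\times_V\tilde V$. For $y\in W$ let $Z_y\subset Z$ be the part lying over $G\cdot(B,\dot yB)\subset\cB\times\cB$. We abbreviate
\[
L:=G^{\Ta},\qquad X:=\fN(V)^{\Ta},\qquad Y:=\tilde V^{\Ta},\qquad E_w:=(\dot wV^-)^{\Ta},
\]
and $B_w:=L\cap\dot wB\dot w^{-1}$. The group $L$ need not be connected. Fixed loci of $\Ta$ in smooth varieties are smooth, and their tangent spaces are the fixed parts of the ambient tangent spaces \cite[Lemma 3.2]{An25a}.

\begin{lemma}\label{lem:fixed}
\begin{enumerate}[label=(\roman*)]
\item The group $L^\circ$ is reductive, each $B_w$ is a Borel subgroup of $L^\circ$, and $N_L(T)/T=W_s$.
\item We have $Y=\bigsqcup_{u\in Ws}Y_u$, where $Y_u\cong L\times^{B_w}E_w$ for any $w$ with $w^{-1}s=u$.
\item We have $X\cap(V_0\oplus\dot wV^-)=E_w$, where $V_0$ is the zero weight space.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $\Ta$ on $G$ and $\cB$ factors through the subgroup scheme of $T$ cut out by $\{\lambda\in X^*\mid\lambda(s)=1\}$. Hence (i) follows from \cite[Lemmas 3.3, 3.6]{An25a}. By the second of these lemmas, each component of $\cB^{\Ta}$ is a flag variety of $L^\circ$, so it contains a point $\dot wB$. Maximal tori of $B_w$ are conjugate, so two such points lie in one $L$-orbit if and only if they lie in one $N_L(T)$-orbit. The fiber of $Y$ over $\dot wB$ is $E_w$, which gives (ii). Part (iii) follows from the equality $\fN(V)\cap(V_0\oplus V^-)=V^-$ of \cite[Lemma 3.9]{An25a}.
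\end{proof}

Let $\mu^a:Y\rightarrow X$ be the restriction of $\mu$, and set
\[
\bS:=\mu^a_*\one_Y\in D^b_L(X),\qquad \cE:=\Hom^*_{D^b_L(X)}(\bS,\bS),\qquad \sR:=H^*_L(\pt).
\]
By the decomposition theorem, $\bS$ is a sum of shifts of simple $L$-equivariant perverse sheaves. We write $\Irr(\bS)$ for the finite set of those that occur. As in \cite[\S8.6]{CG97}, $\cE$ is the convolution algebra $H^L_*(Z^{\Ta})$, and it acts $\sR$-linearly on
\[
\sP:=H^*_L(Y)=\bigoplus_{u\in Ws}\sP_u,\qquad \sP_u=\Sym(\CC\otimes X^*).
\]
Here $\lambda\in X^*$ stands for the first Chern class of the line bundle $G\times^B\lambda$. The $T$-fixed points of $Y$ are the points $(\dot wB,0)$, which we denote by $w$, and $p\in\sP$ restricts to $p|_w=w(p_{w^{-1}s})$. We let $W$ act on $\sP$ by $(yp)_u:=y(p_{y^{-1}u})$. Then $(yp)|_w=p|_{wy}$ and $\sP^W=\Sym(\CC\otimes X^*)^{W_s}=\sR$.

\subsection{Completions}
The algebra $\cH_t$ contains $\CC[X^*]=\cO(\cT)$ and is a free left module over it on the standard basis $T_y$, $y\in W$, of the finite Hecke algebra. For a simple root $\alpha$ we have $(T_{s_\alpha}+1)(T_{s_\alpha}-t_\alpha)=0$ and
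\[
e^\lambda T_{s_\alpha}-T_{s_\alpha}e^{s_\alpha\lambda}=(t_\alpha-1)\frac{e^\lambda-e^{s_\alpha\lambda}}{1-e^{-\alpha}}.
\]
By \cite[Lemma 2.11]{An25a}, the element $D_\alpha:=-(T_{s_\alpha}+t_\alpha e^\alpha)$ acts on the antispherical module $\CC[X^*]$ by
\begin{equation}\label{eq:D}
D_\alpha=\frac{1-t_\alpha e^\alpha}{1-e^{-\alpha}}\,(1-e^{-\alpha}s_\alpha).
\end{equation}

Let $\mathfrak m_s$ be the maximal ideal of the central subalgebra $\CC[X^*]^W$ given by $s$, and put $\cH_{\chi_a}:=\cH_t/\mathfrak m_s\cH_t$. Let $\sR_+\subset\sR$ be the augmentation ideal. A wide hat denotes completion at $\mathfrak m_s$ or at $\sR_+$. The completion of $\CC[X^*]$ is the product of the completed local rings of $\cT$ at the points of $Ws$. Thus
\[
e^\lambda\mapsto\big(\lambda(u)\exp(\lambda)\big)_{u\in Ws}
\]
identifies it $W$-equivariantly with $\widehat{\sP}$, and identifies the completion of $\CC[X^*]^W$ with $\widehat{\sR}$.

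The next result is an equivariant version of \cite[Theorem 3.10]{An25a} that holds for all $G$. We prove it by comparing polynomial representations, a method familiar from graded and quiver Hecke algebras \cite{Lu89,VV11}.

\begin{proposition}\label{prop:completion}
The algebra $\cE$ is a finite $\sR$-module. It is spanned by products of Chern classes with classes of algebraic cycles, so it is concentrated in even degrees. There is an isomorphism of $\widehat{\sR}$-algebras $\widehat{\cH}_t\cong\widehat{\cE}$.
\end{proposition}

\begin{proof}
Let $N(y):=\{\alpha\in\Phi^+\mid y^{-1}\alpha\in\Phi^-\}$. The fiber of the first projection $Z_y\rightarrow\cB$ over $\dot wB$ is $\hat T$-equivariantly isomorphic to the linear representation
\begin{equation}\label{eq:fiber}
\prod_{\alpha\in N(y)}U_{-w\alpha}\times\bigoplus_{\alpha\in\Phi^+\setminus N(y)}V_{-w\alpha},
\end{equation}
where the $U_\beta$ are the root groups. Its fixed locus is an affine space. Hence $H^L_*(Z_y^{\Ta})$ is a free $\sP$-module on the fundamental class. All these groups are even, so the long exact sequences of the Bruhat filtration split into short exact sequences. It follows that $\cE$ is a free left $\sP$-module on the classes $\xi_y$ of the closures of the $Z_y^{\Ta}$. This proves the first two assertions.

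We next compute the action on $\sP$. In localized $T$-equivariant homology, write $\xi\in\cE$ as $\sum\xi_{w,w'}[(w,w')]$. If $\mathrm{eu}$ denotes the product of the weights, then
\[
(\xi\star p)|_w=\sum_{y\in W}\mathrm{eu}(T_wY)\,\xi_{w,wy}\,(yp)|_w .
\]
So $\xi$ acts by an operator $\sum_yc_y\,y$ with $c_y\in\bigoplus_u\Frac(\sP_u)$. For fixed $u$, the maps $p\mapsto(yp)_u$ are distinct ring homomorphisms to a field. By Dedekind's lemma the operator determines the $c_y$, and the same is true after completion.

For $\alpha\in\Phi^+$ define $f_\alpha,g_\alpha,\epsilon_\alpha\in\sP$ by
\[
(f_\alpha)_u=\begin{cases}-\alpha&\text{if }t_\alpha\alpha(u)=1,\\1&\text{otherwise,}\end{cases}
\qquad
\big((g_\alpha)_u,(\epsilon_\alpha)_u\big)=\begin{cases}(-\alpha,-1)&\text{if }\alpha(u)=1,\\(1,1)&\text{otherwise.}\end{cases}
\]
For $u=w^{-1}s$, these two conditions say that $\Ta$ fixes $V_{-w\alpha}$ and $U_{-w\alpha}$, respectively. The coefficient of a fundamental class at a smooth fixed point is the inverse Euler class of the tangent space. Thus \eqref{eq:fiber} gives
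\begin{equation}\label{eq:leading}
\xi_y=\Big(\prod_{\alpha\in N(y)}f_\alpha g_\alpha^{-1}\Big)\,y+\sum_{y'<y}c_{y,y'}\,y'.
\end{equation}
In particular $\widehat{\cE}$ acts faithfully on $\widehat{\sP}$, and we regard it as an algebra of operators.

Let $\alpha$ be simple. The closure $\overline{Z}_{s_\alpha}$ is a $\mathbb P^1$-bundle over $G\times^B(V^-\cap\dot s_\alpha V^-)$ by \cite[Lemma 2.15]{An25a}. Its $T$-fixed points are $(w,w)$ and $(w,ws_\alpha)$, where the $\mathbb P^1$ has tangent weights $w\alpha$ and $-w\alpha$. The class $\tau_\alpha\in\cE$ of its $\Ta$-fixed locus therefore acts by
\[
\tau_\alpha=f_\alpha g_\alpha^{-1}(s_\alpha+\epsilon_\alpha).
\]
For every $\beta\in\Phi^+$, the elements $1-t_\beta e^\beta$ and $1-e^{-\beta}$ of $\widehat{\sP}$ are unit multiples of $f_\beta$ and $g_\beta$. By \eqref{eq:D}, the operator $D_\alpha$ is thus a unit multiple of
\[
f_\alpha g_\alpha^{-1}(s_\alpha-e^\alpha)=\tau_\alpha-f_\alpha\,\frac{e^\alpha+\epsilon_\alpha}{g_\alpha}.
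\]
The last fraction lies in $\widehat{\sP}$. So the antispherical action defines an algebra homomorphism $\widehat{\cH}_t\rightarrow\widehat{\cE}$ which is the identity on $\widehat{\sP}$.

Choose a reduced expression $s_{\alpha_1}\cdots s_{\alpha_r}$ for each $y$ and put $D_y:=D_{\alpha_1}\cdots D_{\alpha_r}$. Since $D_y$ equals $\pm T_y$ up to lower terms, the $D_y$ form a $\widehat{\sP}$-basis of $\widehat{\cH}_t$. As an operator, $D_y$ involves only elements $y'\le y$, and the coefficient of $y$ is
\[
\prod_{\alpha\in N(y)}\frac{-e^{-\alpha}(1-t_\alpha e^\alpha)}{1-e^{-\alpha}}.
\]
This is a unit multiple of the leading coefficient in \eqref{eq:leading}. Hence the matrix expressing the $D_y$ in terms of the $\xi_y$ is triangular with invertible diagonal, and the homomorphism is bijective.
\end{proof}

Let $\bar\cE$ be the maximal semisimple quotient of the finite-dimensional graded algebra $\cE/\sR_+\cE$. Finitely generated graded $\cE$-modules have minimal projective resolutions. We say that $\cE$ has \emph{finite global dimension} if these resolutions are all finite. For left and right modules alike, this means that $\Tor_i^\cE(\bar\cE,\bar\cE)=0$ for $i\gg0$.

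\begin{corollary}\label{cor:simples}
\begin{enumerate}[label=(\roman*)]
\item There is a canonical bijection between $\Irr(\cH_{\chi_a})$ and $\Irr(\bS)$.
\item The algebra $\cE$ has finite global dimension if and only if all modules in $\Irr(\cH_{\chi_a})$ have finite projective dimension over $\cH_t$.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{prop:completion} gives $\cH_{\chi_a}\cong\cE/\sR_+\cE$. Write $\bS=\bigoplus_{F\in\Irr(\bS)}M_F\otimes F$ with graded multiplicity spaces $M_F$. The groups $\Hom^{>0}(F,F')$ span an ideal of $\cE$ with quotient $\prod_F\End(M_F)$. This ideal contains $\sR_+\cE$ and is nilpotent modulo $\sR_+\cE$, since $\cE/\sR_+\cE$ is finite-dimensional. So the $M_F$ are the simple $\cH_{\chi_a}$-modules, as in \cite[Theorem 8.6.12]{CG97}.

By flat base change, $\Tor^{\cH_t}_i(\bar\cE,\bar\cE)$ and $\Tor^{\cE}_i(\bar\cE,\bar\cE)$ can both be computed over the common completion. The algebra $\cH_t$ is finite over $\CC[X^*]^W$ and $\bar\cE$ is supported at $\mathfrak m_s$. So the former groups vanish for $i\gg0$ exactly when $\bar\cE$ has finite projective dimension over $\cH_t$.
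\end{proof}

\subsection{Parahoric subalgebras}\label{sec:parahoric}
Let $S_\aff$ be the set of Coxeter generators of $W\ltimes\ZZ\Phi$. Besides the simple reflections of $W$, it contains one affine reflection for each irreducible component of $\Phi$. That reflection has parameter $t_\theta$, where $\theta^\vee$ is the highest coroot of the component. For $J\subset S_\aff$ let $\cH_J$ be the Iwahori-Hecke algebra of the Coxeter group $W_J$. By \cite[\S3]{Lu89},
\[
\cH_t\cong\cH_{S_\aff}\rtimes\Omega,\qquad\Omega\cong X^*/\ZZ\Phi.
\]
The parahoric subalgebras are the $\cH_J$ with $W_J$ finite. The next lemma is a variant of results in \cite{OpS09,OlS14}. We include a proof because our parameters are arbitrary.

\begin{lemma}\label{lem:parahoric}
\begin{enumerate}[label=(\roman*)]
\item An $\cH_t$-module has finite projective dimension if and only if it is projective over every parahoric subalgebra.
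\item The parameter $t$ is regular if and only if every simple $\cH_t$-module has finite projective dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
A parahoric subalgebra $\cH_J$ is symmetric, so its modules of finite projective dimension are projective. Since $\cH_t$ is free over $\cH_J$, this proves the `only if' part of (i).

Conversely, let $M$ be projective over all parahoric subalgebras. We show by induction on $|J|$ that its projective dimension over $\cH_J$ is bounded in terms of $|J|$. We may assume that $W_J$ is infinite. The modules $\cH_J\otimes_{\cH_K}M$ for $K\subset J$, with the natural surjections, form a commutative cube. We claim that its total complex is acyclic.

Put $J(w):=\{r\in J\mid wr>w\}$ for $w\in W_J$. Then $\cH_J\otimes_{\cH_K}M$ is the direct sum of the $T_w\otimes M$ with $K\subset J(w)$. Filter by the length of $w$. The associated graded complex is the sum over $w\in W_J$ of the total complexes of the constant cubes with value $M$ on the subsets of $J(w)$. Each $J(w)$ is non-empty because $W_J$ is infinite. So these complexes are acyclic, which proves the claim.

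Thus $M$ has a finite resolution by sums of modules $\cH_J\otimes_{\cH_K}M$ with $K\subsetneq J$. As $\cH_J$ is free over $\cH_K$, this completes the induction. The group $\Omega$ is finitely generated abelian and has finite cohomological dimension over $\CC$. The spectral sequence
\[
H^p(\Omega,\Ext^q_{\cH_{S_\aff}}(M,-))\Rightarrow\Ext^{p+q}_{\cH_t}(M,-)
\]
now bounds the projective dimension of $M$ over $\cH_t$ by a number $d$ depending only on the root datum. This proves (i) and the `only if' part of (ii).

If all simple modules have finite projective dimension, then these dimensions are at most $d$. Since $\cH_t$ is finite over a central noetherian subalgebra, its global dimension is then at most $d$. Any module $M$ over a parahoric subalgebra $\cH_J$ is a summand of the restriction of $\cH_t\otimes_{\cH_J}M$, so it is projective by (i). Hence $\cH_J$ is semisimple.
\end{proof}

\section{Hyperbolic localization and the Springer block}\label{sec:block}

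Let $\cC\subset D^b_L(X)$ be the thick subcategory generated by $\bS$. It consists of the complexes whose perverse cohomology sheaves have all their composition factors in $\Irr(\bS)$. Let $\cC^\perp$ be the full subcategory of objects $F$ with $\Hom^*(\bS,F)=0$. In this section we make no assumption on the number of orbits.

\subsection{An orthogonal decomposition}
We use Braden's theorem \cite[Theorem 1]{Br03} in the following form. Let $\Gm$ act linearly on a vector space, with fixed subspace $E^0$ and with attracting and repelling subspaces $E^\pm\supset E^0$. Let $g^\pm$ be the inclusions of $E^\pm$ and let $\pi^\pm:E^\pm\rightarrow E^0$ be the projections. Then for every $\Gm$-equivariant complex $F$,
\begin{equation}\label{eq:braden}
\pi^+_!(g^+)^*F\cong\pi^-_*(g^-)^!F.
\end{equation}

\begin{lemma}\label{lem:braden}
For $F\in D^b_L(X)$, we have $\Hom^*(\bS,F)=0$ if and only if $\Hom^*(F,\bS)=0$.
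\end{lemma}

\begin{proof}
Let $i_w:E_w\hookrightarrow X$ be the inclusion. By adjunction, Lemma \ref{lem:fixed}(ii) and the induction equivalence, $\Hom^*(\bS,F)$ is, up to shifts, the sum of the groups
\[
H^*_{B_w}(E_w,i_w^!F)=H^*_T(E_w,i_w^!F)
\]
over any set of representatives $w$ of $W_s\backslash W$. Such a group vanishes if and only if the non-equivariant group $H^*(E_w,i_w^!F)$ vanishes. Indeed, the lowest non-zero degree of the latter survives in the spectral sequence that computes the former. Hence
\[
\Hom^*(\bS,F)=0\iff H^*(E_w,i_w^!F)=0\text{ for all }w\in W.
\]
Each $\mu^a_*\one_{Y_u}$ is self-dual up to a shift. Applying the above to the Verdier dual of $F$ gives
\[
\Hom^*(F,\bS)=0\iff H^*_c(E_w,i_w^*F)=0\text{ for all }w\in W.
\]

Extend $F$ by zero to $V^{\Ta}$, and let $\Gm$ act through a cocharacter of $T$ that is positive on $w\Phi^-$. By Lemma \ref{lem:fixed}(iii), the attracting and repelling subspaces meet $X$ in $E_w$ and $E_{ww_0}$. Both sides of \eqref{eq:braden} are therefore supported at the origin, and we get
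\[
H^*_c(E_w,i_w^*F)\cong H^*(E_{ww_0},i_{ww_0}^!F).
\]
Since $w\mapsto ww_0$ permutes $W$, the two conditions agree.
\end{proof}

So there are no non-zero morphisms between $\cC$ and $\cC^\perp$ in either direction.

\begin{proposition}\label{prop:block}
If $\cE$ has finite global dimension, then $D^b_L(X)=\cC\oplus\cC^\perp$.
\end{proposition}

\begin{proof}
Let $F\in D^b_L(X)$. The graded $\cE$-module $\Hom^*(\bS,F)$ is finitely generated, even over $\sR$. So it has a finite resolution by finitely generated graded projectives. Lemma \ref{lem:approx} gives a triangle $F'\rightarrow F\rightarrow F''\rightarrow F'[1]$ with $F'\in\cC$ and $F''\in\cC^\perp$. The last map vanishes by Lemma \ref{lem:braden}, so $F\cong F'\oplus F''$.
\end{proof}

\subsection{Orbits and local systems}
Let $x\in X$, and let $j:\cO\hookrightarrow X$ be the inclusion of its $L$-orbit. The map $L/L_x\rightarrow\cO$ is a universal homeomorphism, so $D^b_L(\cO)\cong D^b_{L_x}(\pt)$. This category is generated by the local systems $\cL_\rho$ with $\rho\in\Irr(A(a,x))$, and
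\begin{equation}\label{eq:orbithom}
\Hom^*(\cL_\rho,\cL_{\rho'})=\Hom_{A(a,x)}\big(\rho,\,H^*_{L_x^\circ}(\pt)\otimes\rho'\big).
\end{equation}
By base change, the costalk of $\bS$ at $x$ is $H_*(\cB_x^{\Ta})$ up to regrading. Hence $\Sigma(a,x)$ is the set of $\rho$ for which $\cL_\rho$ occurs in a cohomology sheaf of $j^!\bS$. In particular, as in \cite[Lemma 4.1]{An25a},
\begin{equation}\label{eq:injection}
\IC(\cO,\rho)\in\Irr(\bS)\ \Longrightarrow\ \rho\in\Sigma(a,x).
\end{equation}

\begin{definition}
A subset of $\Irr(A(a,x))$ is saturated if \eqref{eq:orbithom} vanishes whenever exactly one of $\rho,\rho'$ belongs to it.
\end{definition}

\begin{theorem}\label{thm:blockDL}
Suppose that $D^b_L(X)=\cC\oplus\cC^\perp$. Then $L$ has finitely many orbits on $X$, and $(x,\rho)\mapsto\IC(L\cdot x,\rho)$ is a bijection $\cP(G,V,a)\rightarrow\Irr(\bS)$. Moreover, for every $x\in X$ the set $\Sigma(a,x)$ is saturated and contains the trivial representation.
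\end{theorem}

\begin{proof}
By assumption, an object with endomorphism ring $\CC$ lies in $\cC$ or in $\cC^\perp$. This applies to $\one_X$, because $X$ is a cone and hence connected. Since $\Hom(\one_X,\bS)=H^0_L(Y)\neq0$, we get $\one_X\in\cC$. All objects of $\cC$ are supported on $\mu^a(Y)$, so $\mu^a$ is surjective. Thus every $\cB_x^{\Ta}$ is a non-empty projective variety, and the permutation representation $H_0(\cB_x^{\Ta})$ contains the trivial representation.

Fix $x$ and $j:\cO\hookrightarrow X$ as above. The functor $j_!$ is fully faithful, so each $j_!\cL_\rho$ lies in $\cC$ or in $\cC^\perp$. Put
\[
\Sigma':=\{\rho\mid j_!\cL_\rho\in\cC\}.
\]
This set is saturated, because $\cC$ and $\cC^\perp$ are mutually orthogonal. Hence $D^b_L(\cO)$ is the direct sum of the subcategories generated by the $\cL_\rho$ with $\rho\in\Sigma'$ and with $\rho\notin\Sigma'$. Decompose $j^!\bS=K'\oplus K''$ accordingly. Then $j_!K''\in\cC^\perp$, so
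\[
\Hom(K'',j^!\bS)=\Hom(j_!K'',\bS)=0.
\]
Therefore $K''=0$, which says that $\Sigma(a,x)\subset\Sigma'$.

If $\rho\in\Sigma'$, then $\IC(\cO,\rho)$ lies in $\Irr(\bS)$, since it is a quotient of ${}^pH^{\dim\cO}(j_!\cL_\rho)$. Together with \eqref{eq:injection}, this gives
\[
\Sigma(a,x)=\Sigma'=\{\rho\mid\IC(\cO,\rho)\in\Irr(\bS)\}.
\]
In particular $\cO\mapsto\IC(\cO,\mathrm{triv})$ embeds the set of all orbits into the finite set $\Irr(\bS)$. So there are finitely many orbits. Every simple equivariant perverse sheaf on $X$ is then of the form $\IC(\cO,\rho)$, and the bijection follows.
\end{proof}

\begin{corollary}\label{cor:regular}
If $t$ is regular, then the conclusions of Theorem \ref{thm:blockDL} hold at $a=(s,t)$ for every $s\in\cT$, and so does \eqref{eq:DL}.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem:parahoric}, Corollary \ref{cor:simples} and Proposition \ref{prop:block}.
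\end{proof}

\begin{corollary}\label{cor:springer}
For every rooted representation $V$, the group $G$ has finitely many orbits on $\fN(V)$, and $\Irr(W)$ is in canonical bijection with $\cP(G,V,(1,1))$.
\end{corollary}

\begin{proof}
Take $a=(1,1)$. Then $\Ta$ is trivial, and the parahoric subalgebras are complex group algebras of finite groups. So Corollary \ref{cor:regular} applies. The algebra $\CC[X^*]/\mathfrak m_1\CC[X^*]$ is local with residue field $\CC$, and $\cH_{\chi_a}$ is its crossed product with $W$. Hence $\Irr(\cH_{\chi_a})=\Irr(W)$.
\end{proof}

\section{A criterion for the Deligne-Langlands correspondence}\label{sec:criterion}

We now turn to the converse. Suppose that some bijection \eqref{eq:DL} exists at $a$. Then $\cP(G,V,a)$ is finite. Each orbit in $X':=\mu^a(Y)$ contributes a pair $(x,\mathrm{triv})$, so $X'$ has finitely many orbits. By \eqref{eq:injection}, the set $\Irr(\bS)$ embeds into $\cP(G,V,a)$, and by Corollary \ref{cor:simples} the two sets have the same size. Hence
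\begin{equation}\label{eq:all}
\IC(L\cdot x,\rho)\in\Irr(\bS)\quad\text{for all }x\in X'\text{ and }\rho\in\Sigma(a,x).
\end{equation}

\subsection{Deformation to generic parameters}
We first show that the sets $\Sigma(a,x)$ are saturated, by moving $a$ inside the stabilizer of $x$. Deformations of this kind are used in \cite{KL87,Ka09,An25a} together with the vanishing of odd homology. Here \eqref{eq:all} takes the place of that vanishing.

\begin{lemma}\label{lem:deform}
Suppose that \eqref{eq:DL} holds at $a$. Then each orbit in $X'$ contains a point $x$ for which there is a pair $a'=(s',t')$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The parameter $t'$ is regular and $\langle t'_i\mid i\in I\rangle$ is torsion-free.
\item The group scheme $\hat T_{a'}$ contains $\Ta$ and fixes $x$. The natural map $A(a',x)\rightarrow A(a,x)$ is surjective.
\item A representation $\rho\in\Irr(A(a,x))$ lies in $\Sigma(a,x)$ if and only if its inflation lies in $\Sigma(a',x)$.
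\end{enumerate}
Moreover, $\Sigma(a,x)$ is saturated.
\end{lemma}

\begin{proof}
Put $\hat L:=L\times\Gm^I$ and let $x\in X'$. The connected group $\Gm^I$ preserves each of the finitely many $L$-orbits in $X'$. So $\hat L_x\rightarrow\Gm^I$ is surjective, with kernel $L_x$. A maximal torus $T_1\subset\hat L_x$ then also surjects onto $\Gm^I$, and $\hat L_x^\circ=L_x^\circ T_1$. After moving $x$ in its orbit, we may assume $T_1\subset\hat T$.

Let $N$ be the normalizer of $T_1$ in $L_x$. It contains the maximal torus $(T_1\cap L_x)^\circ$ of $L_x$. It meets every component of $L_x$, because all maximal tori of $\hat L_x$ are conjugate under $L_x^\circ$. The group $N$ acts on $T_1$ through a finite quotient and preserves the projection to $\Gm^I$. Averaging cocharacters shows that the torus $T_2:=(T_1^N)^\circ$ still surjects onto $\Gm^I$.

Choose $b\in\CC^\times\otimes X_*(T_2)$ such that $a':=ab$ has regular parameter and $\lambda(a')\ne1$ for every $\lambda\in X^*(\hat T)$ that is non-trivial on $T_2$. This is possible because the regular parameters form a non-empty Zariski open set, so we only have to avoid countably many proper closed subsets of a complex torus. The $t_i'$ are then multiplicatively independent, which proves (i).

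A character is trivial on $a'$ if and only if it is trivial on both $a$ and $T_2$. Thus $\hat T_{a'}=\Ta\cdot T_2$. The stabilizer of $x$ in $G^{\hat T_{a'}}$ is therefore $L'_x:=(L_x)^{T_2}$, which contains $N$. This proves (ii).

Write $\mathcal F:=\cB_x^{\Ta}$, so that $\mathcal F^{T_2}=\cB_x^{\hat T_{a'}}$. Let $\mathsf Q$ be the fraction field of $H^*_{T_2}(\pt)$. The localization theorem gives an $A(a',x)$-equivariant isomorphism
\begin{equation}\label{eq:loc}
\mathsf Q\otimes_{H^*_{T_2}(\pt)}H^{T_2}_*(\mathcal F)\cong\mathsf Q\otimes_\CC H_*(\mathcal F^{T_2}).
\end{equation}
If the inflation of $\rho$ occurs on the right, then it occurs in $H^{T_2}_*(\mathcal F)$. The equivariant spectral sequence $H^*_{T_2}(\pt)\otimes H_*(\mathcal F)\Rightarrow H^{T_2}_*(\mathcal F)$ then shows that it occurs in $H_*(\mathcal F)$, since $A(a',x)$ acts trivially on $H^*_{T_2}(\pt)$.

Conversely, let $\rho\in\Sigma(a,x)$. The complex $\bS$ is also a semisimple object of $D^b_{\hat L}(X)$. Its simple summands stay simple on restriction to $L$, because $\hat L/L$ is connected. By \eqref{eq:all}, a shift of $\IC(L\cdot x,\rho)$ therefore lifts to an $\hat L$-equivariant summand of $\bS$. The costalk of this summand at $x$ is concentrated in one degree, and $L'_x\times T_2$ acts on it through $\rho$. So $H^*_{T_2}(\pt)\otimes\rho$ is a direct summand of $H^{T_2}_*(\mathcal F)$. It survives in \eqref{eq:loc}, which proves (iii).

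Finally, $\Sigma(a',x)$ is saturated by Corollary \ref{cor:regular}. The groups $L_x$ and $L'_x$ share a maximal torus, so the $A(a',x)$-equivariant map $H^*_{L_x^\circ}(\pt)\rightarrow H^*_{(L'_x)^\circ}(\pt)$ is injective. Thus the space \eqref{eq:orbithom} for $\rho,\rho'$ embeds into the corresponding space for their inflations. By (iii), the set $\Sigma(a,x)$ is saturated.
\end{proof}

\subsection{Proof of the criterion}
We write $\langle\bS\rangle_n$ for the objects that can be built from $\bS$ in $n$ steps (see Appendix \ref{sec:app}).

\begin{proposition}\label{prop:converse}
If \eqref{eq:DL} holds at $a$, then $\cC=\langle\bS\rangle_n$ for some $n$, and $\cE$ has finite global dimension.
\end{proposition}

\begin{proof}
For an orbit $j:\cO=L\cdot x\hookrightarrow X$ contained in $X'$, put $\cL_\cO:=\bigoplus_{\rho\in\Sigma(a,x)}\cL_\rho$. Let $\cC_\cO\subset D^b_L(\cO)$ be the thick subcategory that it generates. Since $j^!\bS\in\cC_\cO$, we have $j^!\cC\subset\cC_\cO$. By the open-closed triangles, any $F$ supported on $X'$ is an iterated extension of the objects $j_*j^!F$, one for each orbit in its support.

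We claim that $j_*\cC_\cO\subset\cC$, and argue by induction on $\dim\cO$. Let $\rho\in\Sigma(a,x)$ and let $F$ be the cone of
\[
\IC(\cO,\rho)\rightarrow j_*\cL_\rho[\dim\cO].
\]
The source lies in $\cC$ by \eqref{eq:all}, and $F$ is supported on $\overline\cO\setminus\cO$. For an orbit $j':\cO'\hookrightarrow X$ in this boundary we have $j'^!j_*=0$. So $j'^!F$ is a shift of $j'^!\IC(\cO,\rho)$ and lies in $\cC_{\cO'}$. By induction $j'_*j'^!F\in\cC$ for all such $\cO'$. Hence $F\in\cC$, and so $j_*\cL_\rho\in\cC$. This proves the claim.

By \eqref{eq:orbithom}, the Ext-algebra of the sum of all the $\cL_\rho$ is graded Morita equivalent to $H^*_{L_x^\circ}(\pt)\rtimes A(a,x)$. This has finite global dimension, because $H^*_{L_x^\circ}(\pt)$ is a polynomial ring. Since $\Sigma(a,x)$ is saturated by Lemma \ref{lem:deform}, the algebra $\Hom^*(\cL_\cO,\cL_\cO)$ is a direct factor of that Ext-algebra. Let $d<\infty$ be its global dimension. No non-zero object of $\cC_\cO$ is right orthogonal to all shifts of $\cL_\cO$, so Lemma \ref{lem:approx} gives $\cC_\cO=\langle\cL_\cO\rangle_{d+1}$.

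By the claim, $j_*\cL_\cO\in\langle\bS\rangle_m$ for some $m$. Hence $j_*\cC_\cO\subset\langle\bS\rangle_{m(d+1)}$. Adding these bounds over the finitely many orbits in $X'$ yields an $n$ with $\cC=\langle\bS\rangle_n$. The last assertion now follows from Lemmas \ref{lem:formal} and \ref{lem:ghost}.
\end{proof}

\begin{theorem}\label{thm:criterion}
For any $a=(s,t)$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item There is a bijection between $\Irr(\cH_{\chi_a})$ and $\cP(G,V,a)$.
\item Every module in $\Irr(\cH_{\chi_a})$ is projective over every parahoric subalgebra.
\item Every module in $\Irr(\cH_{\chi_a})$ has finite projective dimension over $\cH_t$.
\item We have $D^b_L(X)=\cC\oplus\cC^\perp$.
\end{enumerate}
If they hold, then $G^{\Ta}$ has finitely many orbits on $\fN(V)^{\Ta}$. A bijection as in (i) is then obtained by sending $(x,\rho)$ to the multiplicity space of $\IC(G^{\Ta}\cdot x,\rho)$ in $\bS$.
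\end{theorem}

\begin{proof}
Conditions (ii) and (iii) are equivalent by Lemma \ref{lem:parahoric}. By Corollary \ref{cor:simples}, condition (iii) says that $\cE$ has finite global dimension. So (iii) implies (iv) by Proposition \ref{prop:block}, and (i) implies (iii) by Proposition \ref{prop:converse}. Finally, (iv) implies (i) and the last two assertions, by Theorem \ref{thm:blockDL} and Corollary \ref{cor:simples}.
\end{proof}

\begin{theorem}\label{thm:global}
The correspondence \eqref{eq:DL} holds at $(s,t)$ for all $s\in\cT$ if and only if $t$ is regular.
\end{theorem}

\begin{proof}
Every simple $\cH_t$-module has a central character. So this follows from Theorem \ref{thm:criterion} and Lemma \ref{lem:parahoric}(ii).
\end{proof}

\section{Regular parameters and the exceptional types}\label{sec:regular}

A finite Hecke algebra over $\CC$ is semisimple if and only if none of its Schur elements vanishes \cite[\S7.4]{GP00}. The Schur elements are known, and semisimplicity fails exactly in the following cases.
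\begin{itemize}
\item One parameter $v$: the Poincar\'e polynomial vanishes at $v$ \cite{GU89}.
\item Type $B_n(v,v')$ with $n\ge2$, where $v$ is the parameter on the subdiagram $A_{n-1}$: either $2\le\ord(v)\le n$, or $v'=-v^j$ for some $|j|<n$ \cite{DJ92}.
\item Type $G_2(v,v')$: either $-1\in\{v,v'\}$, or $\ord(vv'^{\pm1})=3$ \cite[\S8.3]{GP00}.
\item Type $F_4(v,v')$: one of $v,v'$ has order $2$, $3$ or $6$, or $\ord(vv'^{\pm1})\in\{2,4,6\}$, or $-1\in\{v^2v'^{\pm1},vv'^{\pm2}\}$ (\cite[Chapter 11]{GP00}, \cite[Appendix]{Ch09}).
\end{itemize}

\begin{proposition}\label{prop:table}
If $\langle t_i\mid i\in I\rangle$ is torsion-free, then $t$ is regular. In types $B_n$, $C_n$, $F_4$ and $G_2$, the non-regular parameters are those listed in Theorem \ref{thm:B}. If all $t_\alpha$ are equal to $q$, then $t$ is regular if and only if $\sum_{w\in W}q^{l(w)}\neq0$.
\end{proposition}

\begin{proof}
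Parahoric subalgebras are tensor products of algebras from the list above. Each condition in that list implies that some monomial in the parameters is a root of unity other than $1$. This proves the first assertion.

For the table it is enough to consider maximal parahoric subalgebras, since semisimplicity passes to parabolic subalgebras. By Section \ref{sec:parahoric}, the affine node carries the short root parameter $t_1$. Removing one node from the affine diagram gives the following types.
\begin{itemize}
\item For $B_n$: the products $B_m(t_2,t_1)\times B_{n-m}(t_2,t_1)$ with $0\le m\le n$.
\item For $C_n$: $B_n(t_1,t_2)$ and the products $D_m(t_1)\times B_{n-m}(t_1,t_2)$ with $2\le m\le n$.
\item For $F_4$: $F_4(t_1,t_2)$, $A_1(t_1)\times B_3(t_2,t_1)$, $A_2(t_1)\times A_2(t_2)$, $A_3(t_1)\times A_1(t_2)$ and $B_4(t_1,t_2)$.
\item For $G_2$: $G_2(t_1,t_2)$, $A_1(t_1)\times A_1(t_2)$ and $A_2(t_1)$.
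\end{itemize}
Here $B_1(v,v')$ means $A_1(v')$. The Poincar\'e polynomial of $A_{m-1}$ vanishes at $v$ exactly when $2\le\ord(v)\le m$. That of $D_m$ vanishes exactly when $2\le\ord(v)\le m$ or $v^j=-1$ for some $1\le j<m$. Collecting the conditions gives the table.

For the last assertion, a finite $W_J$ maps isomorphically onto a reflection subgroup of $W$. Its Poincar\'e polynomial therefore divides that of $W$.
\end{proof}

For $G_2$, Antor's parameterization by orbits alone extends to all regular parameters.

\begin{corollary}\label{cor:G2}
Let $G=G_2$ in characteristic $3$ and $V=\mathfrak g_s\oplus\mathfrak g/\mathfrak g_s$. Then \eqref{eq:DL} holds at $a=(s,t_1,t_2)$ for all $s$ if and only if
\[
(1+t_1)(1+t_2)(1+t_1+t_1^2)(1+t_1t_2+t_1^2t_2^2)(t_1^2+t_1t_2+t_2^2)\neq0.
\]
In that case it takes the form $\Irr(\cH_{\chi_a})\overset{1:1}{\longleftrightarrow}\fN(V)^{\Ta}/G^{\Ta}$.
\end{corollary}

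\begin{proof}
The first assertion follows from Theorem \ref{thm:global} and Proposition \ref{prop:table}. Now let $t$ be regular. By Corollary \ref{cor:regular}, each $\Sigma(a,x)$ contains the trivial representation. We must show that it contains nothing else.

Choose $x$ in its orbit and $a'$ as in Lemma \ref{lem:deform}. Since $\langle t_1',t_2'\rangle$ is torsion-free, \cite[Theorem 5.5]{An25a} says that the number of simple modules at $a'$ equals the number of orbits at $a'$. By Corollary \ref{cor:regular}, the pairs with trivial representation then exhaust $\cP(G,V,a')$. So $\Sigma(a',x)=\{\mathrm{triv}\}$, and Lemma \ref{lem:deform}(iii) gives $\Sigma(a,x)=\{\mathrm{triv}\}$.
\end{proof}

In particular, it suffices that $\langle t_1,t_2\rangle$ has no element of order $2$ or $3$. This confirms the sufficient condition suggested in \cite[Remark 5.8]{An25a}. We close with two examples. The first illustrates an entry of the table directly.

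\begin{example}
Let $G=F_4$ in characteristic $2$ and $V=\mathfrak g_s\oplus\mathfrak g/\mathfrak g_s$. Let $\alpha_1,\alpha_2$ be the long simple roots, $\alpha_3,\alpha_4$ the short ones, and $\tilde\alpha=2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4$ the highest root. Take $t_2$ of order $6$ and $t_1$ of infinite order, and define $s$ by
\[
\alpha_1(s)=\alpha_2(s)=t_2,\qquad\alpha_3(s)=t_1^{-1},\qquad\alpha_4(s)=t_1^2.
\]
Then $L=T$, and the weights of $V^{\Ta}$ are $\alpha_1$, $\alpha_2$, $-\tilde\alpha$, $\alpha_3+\alpha_4$ and $-\alpha_3$. The first four are linearly independent and the fifth is a positive combination of them. So $X=V^{\Ta}$ has dimension $5>\dim T$, and there are infinitely many orbits.
\end{example}

The second shows that Theorem \ref{thm:criterion} depends on $s$ and not only on $t$.

\begin{example}
In the setting of Corollary \ref{cor:G2}, take $t_1$ of order $3$ and $t_2\neq1$, so that $t$ is not regular. Let $s$ take the value $t_1$ on the short simple root and $1$ on the long one. Then $L=SL_3$, and $X=V^{\Ta}$ is a three-dimensional simple module. It has two orbits, both with connected stabilizers. One component of $Y$ is the blow-up of $X$ at the origin, so both orbits contribute to $\Irr(\bS)$. Thus \eqref{eq:DL} holds at $(s,t)$.
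\end{example}

\appendix
\section{Generation and formality}\label{sec:app}

Let $S$ be an object of an idempotent complete triangulated category. The subcategory $\langle S\rangle_1$ consists of the summands of finite sums of shifts of $S$. The subcategory $\langle S\rangle_{n+1}$ consists of the summands of extensions of an object of $\langle S\rangle_n$ by an object of $\langle S\rangle_1$. An extension of objects of $\langle S\rangle_m$ and $\langle S\rangle_n$ lies in $\langle S\rangle_{m+n}$. A morphism is a \emph{ghost} if $\Hom^*(S,-)$ sends it to zero. The ghost lemma says that a composite of $n$ ghosts vanishes if its source lies in $\langle S\rangle_n$. We refer to \cite{Ro08} for these facts. Lemmas \ref{lem:approx} and \ref{lem:ghost} are graded versions of standard arguments from that theory.

\begin{lemma}\label{lem:approx}
Suppose that the right $\Hom^*(S,S)$-module $\Hom^*(S,F)$ has a resolution of length at most $d$ by finitely generated graded projectives. Then there is a triangle $F'\rightarrow F\rightarrow F''\rightarrow F'[1]$ with $F'\in\langle S\rangle_{d+1}$ and $\Hom^*(S,F'')=0$.
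\end{lemma}

\begin{proof}
The surjection from the first projective onto $\Hom^*(S,F)$ is induced by a morphism $S_0\rightarrow F$ with $S_0\in\langle S\rangle_1$. If $F_1$ is its cone, then $\Hom^*(S,F_1)$ is a shift of the kernel. For $d=0$ we are done. Otherwise induction gives a triangle $F_1'\rightarrow F_1\rightarrow F''\rightarrow F_1'[1]$ with $F_1'\in\langle S\rangle_d$. By the octahedral axiom, the fiber of $F\rightarrow F_1\rightarrow F''$ is an extension of $F_1'$ by $S_0$.
\end{proof}

The next lemma is an instance of the principle that purity implies formality \cite{Su77,DH21}. The non-equivariant statement for Springer sheaves is due to Antor \cite{An24}. We regard $\cE$ as a dg-algebra with zero differential.

\begin{lemma}\label{lem:formal}
There is a triangulated equivalence from $\cC$ to the category of perfect right dg-modules over $\cE$ which sends $\bS$ to $\cE$.
\end{lemma}

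\begin{proof}
We use the $\overline{\mathbb Q}_\ell$-linear enhancement of the constructible derived category \cite{HRS23}, extended to quotient stacks by descent. By Morita theory \cite{Ke06}, $\cC$ is the perfect derived category of $R\Hom(\bS,\bS)$. It remains to show that this dg-algebra is formal.

Choose a finitely generated field $k_0\subset k$ over which $L$, its actions, the map $\mu^a$, and the cycles and line bundles of Proposition \ref{prop:completion} are all defined. The $\ell$-adic cyclotomic character $\kappa$ has infinite image on $\mathrm{Aut}(k/k_0)$. So we can choose $\sigma$ in this group with $\kappa(\sigma)$ of infinite order. Pullback along $\sigma$ fixes $\bS$ and induces an automorphism of $R\Hom(\bS,\bS)$. The Tate twist $\cE^{2i}(i)$ is spanned by algebraic classes defined over $k_0$, and these are $\sigma$-invariant. Hence $\sigma$ acts on $\cE$ by the automorphism $\vartheta$ which is multiplication by $c^m$ in degree $m$, for a scalar $c$ that is not a root of unity.

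Homotopy transfer gives a minimal $A_\infty$-structure $(m_r)_{r\ge2}$ on $\cE$, together with an $A_\infty$-automorphism $(\varphi_r)_{r\ge1}$ with $\varphi_1=\vartheta$. Suppose that $r\ge2$ and $\varphi_2=\dots=\varphi_{r-1}=0$. Transport both structures along the $A_\infty$-isotopy whose only higher component is a map $\psi_r$ of degree $1-r$. This leaves the lower components unchanged and replaces $\varphi_r$ by
\[
\varphi_r+\psi_r\vartheta^{\otimes r}-\vartheta\psi_r=\varphi_r+(1-c^{1-r})\,\psi_r\vartheta^{\otimes r}.
\]
Since $c^{1-r}\ne1$, we can choose $\psi_r$ so that this vanishes. Each arity is changed only finitely often, so in the limit the automorphism is strict. Then $\vartheta m_r=m_r\vartheta^{\otimes r}$ for all $r$. As $m_r$ has degree $2-r$, this forces $m_r=0$ for $r>2$.
\end{proof}

\begin{lemma}\label{lem:ghost}
If every perfect right dg-module over $\cE$ lies in $\langle\cE\rangle_n$ for one fixed $n$, then $\cE$ has finite global dimension.
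\end{lemma}

\begin{proof}
We may assume $n\ge2$. Let $\dots\rightarrow Q_1\rightarrow Q_0$ be the minimal graded projective resolution of the right module $\bar\cE$. Let $Q[i,j]$ be the complex $Q_j\rightarrow\dots\rightarrow Q_i$, regarded as a perfect dg-module by totalization. The identity on common terms defines chain maps
\[
Q[0,n]\rightarrow Q[1,n+1]\rightarrow\dots\rightarrow Q[n,2n].
\]
The complex $Q[i,i+n]$ has homology only in positions $i$ and $i+n$, where the next complex has none. So all $n$ maps are ghosts, and their composite vanishes by the ghost lemma. After applying $-\otimes_\cE\bar\cE$, all differentials become zero by minimality, while the composite is the identity on $Q_n\otimes_\cE\bar\cE$. Hence $Q_n\otimes_\cE\bar\cE=0$, and so $Q_n=0$.
\end{proof}

\end{document}
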